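\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\e{\varepsilon}
\def\1{\mathbf 1}
\def\U{\mathcal U}
\def\V{\mathcal V}
\def\NN{\mathcal N}
\def\G{\mathcal G}
\def\D{\mathcal D}
\newcommand{\p}{\partial}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\title[The size of singular sets for smooth data]{The sharp Minkowski dimension of singular sets in optimal transport with smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge2$ we construct a $C^\infty$, twisted and nondegenerate cost for which the optimal map from the uniform measure on a cube to itself is discontinuous on a set of Minkowski dimension $n-2/3$. We also show that, for smooth costs and densities, this is the largest possible Minkowski dimension of an interior singular set.
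\end{abstract}

\maketitle

\section{Introduction}

Optimal transport maps between smooth densities can be discontinuous. For the quadratic cost this is caused by the shape of the target: the map is smooth if the target is convex, and may tear otherwise \cite{Caf92}. For a general cost there is a second source of singularities, namely the failure of the curvature condition of Ma, Trudinger, and Wang \cite{MTW,L}. In both cases the singularities are confined to a closed set of measure zero. This was proved by Figalli and Kim \cite{F,FK} for the quadratic cost, and by De Philippis and Figalli \cite{DF} in general (see \cite{GO,OPR} for a variational approach).

It is then natural to ask how large the singular set can be, a problem raised in \cite{DFs}. A tear is a hypersurface, so the obvious guess is that smooth data produce a singular set of codimension one. For the quadratic cost this is supported by the study of special targets \cite{KM,CLL,MRa}, and by the following recent result of Chen, Li, Li, Liu, and Wu \cite{CLLLW}:

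\begin{theorem}\label{thm:quad}
Let $X,Y\subset\R^n$ be bounded connected open sets with $C^\infty$ boundary, carrying smooth probability densities bounded away from zero and infinity. Then the optimal map for the cost $|x-y|^2/2$ is smooth outside a relatively closed set of Hausdorff dimension at most $n-1$.
\end{theorem}

In this paper we consider general smooth costs, and we measure the singular set by the volume of its neighborhoods, that is, by its Minkowski (or box-counting) dimension. We find the optimal value, which turns out to be larger than $n-1$.

Let $X,Y\subset \R^n$ be bounded open sets. We assume that, for some open sets $X_0\supset\overline X$ and $Y_0\supset \overline Y$:
\begin{enumerate}
\item[{\bf (C0)}] $c\in C^\infty(X_0\times Y_0)$.
\item[{\bf (C1)}] $D_xc(x,\cdot)$ is injective on $Y_0$ for every $x\in X_0$.
\item[{\bf (C2)}] $D_yc(\cdot,y)$ is injective on $X_0$ for every $y\in Y_0$.
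\item[{\bf (C3)}] $D_{xy}c$ is invertible at every point of $X_0\times Y_0$.
\end{enumerate}
Let $T$ be the optimal map between two smooth positive densities on $X$ and $Y$. Its \emph{singular set} $\Sigma$ consists of the points of $X$ having no neighborhood on which $T$ is a smooth diffeomorphism, and $J\subset\Sigma$ denotes its set of \emph{discontinuity points}. We write $\NN_r(E)$ for the $r$-neighborhood of $E$. A bounded set $E\subset\R^n$ has Minkowski dimension $d$ if $|\NN_r(E)|=r^{n-d+o(1)}$ as $r\to0$.

Our main result is the following:

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $X=Y=(-1,1)^n$. There exists $W\in C_c^\infty(\R^2)$ such that the cost
\[
c(x,y)=\frac12|x-y|^2+W(x_1,y_2)
\]
satisfies {\bf (C0)}-{\bf (C3)}, and the optimal map $T$ from the uniform measure on $X$ to the uniform measure on $Y$ satisfies
\[
r^{2/3+o(1)}\le|\NN_r(J)|\le|\NN_r(\Sigma)|\le Cr^{2/3}\qquad\text{as }r\to0.
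\]
In particular, both $J$ and $\Sigma$ have Minkowski dimension $n-2/3$. If $n=2$, then $T$ is the identity near $\p X$.
\end{theorem}

The upper bound is a general fact, so the example cannot be improved:

\begin{theorem}\label{thm:upper}
Let $c$ satisfy {\bf (C0)}-{\bf (C3)}, let $f$ and $g$ be smooth positive probability densities on $X$ and $Y$, and let $\gamma=(\Id,T)_\sharp f$ be the optimal plan. Let $K\subset X$ be a compact set which is not sent to the boundary, in the sense that $\spt\gamma\cap(K\times\p Y)=\emptyset$. Then
\[
|\NN_r(\Sigma\cap K)|\le Cr^{2/3}\qquad\forall\,r\in(0,1).
\]
\end{theorem}

Let us explain the difficulty in Theorem \ref{thm:main}. To reach the exponent $2/3$ we need about $N$ parallel tears at mutual distance $N^{-3}$, for arbitrarily large $N$. Such tears are opened by a forcing with frequency $N$ and amplitude about $N^{-2}$, and smooth data cannot supply this forcing directly, because their oscillations at frequency $N$ are smaller than every power of $1/N$. We show that the transport problem can generate the high frequency by itself. A tear couples distant points, and a suitable family of tears multiplies the frequency of an oscillation by an integer $M$ while essentially preserving its amplitude. With $D$ families in series, a cost oscillating at frequency $M$ produces tears at frequency $N=M^{D+1}$. We then let $D\to\infty$.

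Two questions are left open. First, $J$ always has Hausdorff dimension at most $n-1$ \cite{Z}, and our example does not decide whether the same holds for $\Sigma$. For the Hausdorff dimension we only obtain the bound $n-2/3$ implied by Theorem \ref{thm:upper}. Second, we do not realize the example with the squared distance of a Riemannian metric.

The construction uses the classical partial Legendre transform. Chains of points linked alternately through the source and the target were studied, for a different purpose, by McCann and Rifford \cite{MRi}. The proof of Theorem \ref{thm:upper} combines the $\e$-regularity theorem of \cite{DF} with cost-exponential coordinates, as in \cite{FKM}, and with the idea of controlling a singular set through the finite mass of the second derivatives, as in \cite{Mo,CLLLW}.

The paper is organized as follows. Section \ref{sect:prel} contains notation and preliminary results. In Section \ref{sect:glue} we deduce Theorems \ref{thm:main} and \ref{thm:upper} from two local statements, Theorems \ref{thm:block} and \ref{thm:radius}, which are proved in Sections \ref{sect:block} and \ref{sect:radius}.

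\section{Notation and preliminary results}\label{sect:prel}

We refer to \cite[Chapters 5, 10, and 11]{V} for the following facts. For a continuous cost on a product of compact sets, a plan $\gamma$ is optimal if and only if there are continuous potentials $u,v$ such that
\[
\D(x,y):=u(x)+v(y)+c(x,y)\ge0,\qquad \D=0\quad\text{on }\spt\gamma .
\]
One can take $u=\max_y(-c-v)$ and $v=\max_x(-c-u)$. When $\D(x,y)=0$ we say that $x$ and $y$ are \emph{in contact}. Under {\bf (C0)}-{\bf (C3)} the potentials are locally semiconvex. If the marginals have densities, the optimal plan is unique, almost every point on either side is in contact with exactly one point on the other, and $\nabla u(x)=-D_xc(x,T(x))$ a.e. For smooth positive densities, $J$ is the set where $u$ is not differentiable, and by the Jacobian equation $X\setminus\Sigma$ is the largest open set where $u$ is smooth.

We will use the following special case of \cite[Theorems 4.3 and 5.3]{DF}, combined with Schauder estimates.

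\begin{theorem}\label{thm:DF}
There exists $\delta_1=\delta_1(n)>0$ with the following property. Let $\mathcal C_1,\mathcal C_2$ be closed sets with $B_{1/3}\subset\mathcal C_1,\mathcal C_2\subset B_3$, and let $c,f,g$ be smooth. Let $u$ be a $c$-convex function whose $c$-subdifferential maps $\mathcal C_1$ into $B_3$, and whose transport map sends $f\1_{\mathcal C_1}$ to $g\1_{\mathcal C_2}$. If
\[
\|f-1\|_{C^1(B_3)}+\|g-1\|_{C^1(B_3)}+\|c+x\cdot y\|_{C^3(B_3\times B_3)}+\big\|u-\tfrac12|x|^2\big\|_{C^0(B_3)}\le\delta_1,
\]
then $u\in C^\infty(B_{1/9})$.
\end{theorem}

In the rest of this section $n=2$. We write $x=(s,\xi)$ and $y=(\eta,t)$, and we consider the cost
\[
c_W(x,y):=-x\cdot y+W(x_1,y_2)=-s\eta-\xi t+W(s,t),
\]
which is equivalent to $|x-y|^2/2+W(x_1,y_2)$. Since $-D_xc_W=(\eta-W_s,t)$ and $-D_yc_W=(s,\xi-W_t)$, conditions {\bf (C0)}-{\bf (C3)} hold for \emph{every} smooth $W$.

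We describe optimal plans through their projection on the $(s,t)$ plane, whose vertical and horizontal lines we call \emph{columns} and \emph{rows}. Set $Q_R:=[-R,R]^2$ and $(a\otimes b)(s,t):=a(s)b(t)$. All the measures $\sigma$ that we consider on this plane have compact support, and the marginals of $|\sigma|$ have bounded densities. We slice them as $\sigma=\sigma_s(dt)\,ds=\sigma^t(ds)\,dt$, and define
\[
\U\sigma(s,t):=\frac12\int|t-t'|\,\sigma_s(dt'),\qquad \V\sigma(s,t):=\frac12\int|s-s'|\,\sigma^t(ds').
\]
Thus $\p_t^2\,\U\sigma=\p_s^2\,\V\sigma=\sigma$.

\begin{lemma}\label{lem:direct}
Let $W\in C(Q_R)$, and let $q:[-R,R]\to(0,\infty)$ be continuous. Let $\gamma$ be an optimal plan for $c_W$ between the Lebesgue measures on
\[
\{|s|\le R,\ |\xi|\le q(s)/2\}\qquad\text{and}\qquad\{|t|\le R,\ |\eta|\le q(t)/2\},
\]
and let $p$ be its projection on the $(s,t)$ plane, so that both marginals of $p$ have density $q$. Then there exist $U,V\in C(Q_R)$ such that:
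\begin{enumerate}
\item[(a)] $\varphi:=W-U-V$ is nonnegative and vanishes on $\spt p$;
\item[(b)] $U(s,\cdot)-\U p(s,\cdot)$ is constant for a.e.\ $s$, and $V(\cdot,t)-\V p(\cdot,t)$ is constant for a.e.\ $t$;
\item[(c)] on $\spt\gamma$, $\xi$ is a subgradient of $U(s,\cdot)$ at $t$, and $\eta$ is a subgradient of $V(\cdot,t)$ at $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u,v$ be potentials, and set
\[
U(s,t):=\max_{|\xi|\le q(s)/2}\{\xi t-u(s,\xi)\},\qquad V(s,t):=\max_{|\eta|\le q(t)/2}\{s\eta-v(\eta,t)\}.
\]
The inequality $\D\ge0$ gives $U+V\le W$. On $\spt\gamma$ equality holds and the two maxima are attained at $\xi$ and $\eta$, which proves (a) and (c). For a.e.\ $s$, the plan $\gamma$ couples the Lebesgue measure on $[-q(s)/2,q(s)/2]$ with $p_s$ along the subdifferential of the convex function $U(s,\cdot)$. Hence $U_t(s,t)=p_s((-\infty,t))-q(s)/2=\p_t\,\U p(s,t)$ for a.e.\ $t$. The same argument applies to $V$.
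\end{proof}

By (a), (b), and continuity, for \emph{every} $s$ the function $U(s,\cdot)$ is convex, has Lipschitz constant at most $q(s)/2$, and is affine on each interval where $\varphi(s,\cdot)>0$. The same holds for $V$ along rows. Moreover, applying $\p_s^2\p_t^2$ to $W=U+V+\varphi$ we obtain
\begin{equation}\label{eq:main}
\Delta p+\p_s^2\p_t^2\varphi=\p_s^2\p_t^2W
\end{equation}
in the sense of distributions inside $Q_R$. We also need a converse.

\begin{lemma}\label{lem:converse}
Let $p\ge0$ be a measure on $Q_L$ whose marginals both have constant density $2L$, and assume that $U:=\U p$ and $V:=\V p$ are continuous. Let $\varphi\ge0$ be continuous and vanish on $\spt p$, and assume that $W:=U+V+\varphi$ is smooth on $Q_L$. Define $\gamma$ by distributing $(s,t)$ according to $p$, and then choosing $\xi$ and $\eta$ independently and uniformly in the intervals
\[
\big[p_s((-\infty,t))-L,\ p_s((-\infty,t])-L\big],\qquad\big[p^t((-\infty,s))-L,\ p^t((-\infty,s])-L\big].
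\]
Then $\gamma$ is the optimal plan for $c_W$ from the Lebesgue measure on $Q_L$ to itself. In addition, if $(s,t')$ is an interior point of $Q_L$ with $\varphi(s,t')>0$ and $|U_t(s,t')|<L$, then $(s,U_t(s,t'))\in J$.
\end{lemma}

\begin{proof}
By construction, $(s,\xi)$ and $(\eta,t)$ are distributed according to the Lebesgue measure on $Q_L$. Set
\[
u(s,\xi):=\max_{|t|\le L}\{\xi t-U(s,t)\},\qquad v(\eta,t):=\max_{|s|\le L}\{s\eta-V(s,t)\}.
\]
Then $u+v+c_W\ge\varphi\ge0$. The two intervals above are the subdifferentials of $U(s,\cdot)$ and $V(\cdot,t)$, so equality holds $\gamma$-a.e. Thus $\gamma$ is optimal and $u$ is its potential. If $\varphi(s,t')>0$, then $U(s,\cdot)$ is affine near $t'$, so $u(s,\cdot)$ has a corner at $U_t(s,t')$.
\end{proof}

\section{The gluing argument and proof of the results}\label{sect:glue}

In this section we derive our results from Theorems \ref{thm:block} and \ref{thm:radius} below.

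The idea for Theorem \ref{thm:main} is to read \eqref{eq:main} from left to right. Suppose that $p,\varphi\ge0$, that $\varphi=0$ on $\spt p$, and that $\Delta p+\p_s^2\p_t^2\varphi$ is smooth. Then, however rough $p$ and $\varphi$ are, they describe an optimal plan for a smooth cost. Pairs of this kind can be rescaled, and can be added when their supports are disjoint. Theorem \ref{thm:block} provides compactly supported pairs with many tears, and we sum a sequence of them.

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to treat $n=2$, since in higher dimension the optimal map is the product of the planar one with the identity. By scaling we may work in $Q_4$ instead of $Q_1$.

\medskip\noindent
$\bullet$ \textit{Step 1: Choice of the blocks.}
Choose even integers $D_k\to\infty$ so slowly that, for $k$ large, $D_k+1\le\sqrt k$ and the constants of Theorem \ref{thm:block} with $D=D_k$ satisfy $M_0\le2^{\sqrt k}$ and $C,C_0,\dots,C_{D_k}\le k$. Set
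\[
M_k:=\big\lceil2^{k/(D_k+1)}\big\rceil,\qquad N_k:=M_k^{D_k+1},\qquad A_k:=N_k^{-2}M_k^{-\sqrt{D_k}},\qquad\rho_k:=k^{-2}.
\]
Then $M_k\ge2^{\sqrt k}$, $N_k=2^{(1+o(1))k}$, and $A_k=2^{-(2+o(1))k}$. For $k\ge k_0$, with $k_0$ large, pick squares $z_k+\rho_kQ_1\subset Q_{1/2}$ whose projections on each axis are pairwise disjoint. If $(p,\varphi)$ is the pair given by Theorem \ref{thm:block} for $D_k$ and $M_k$, we define
\[
p_k(z):=A_k\,p\Big(\frac{z-z_k}{\rho_k}\Big),\qquad\varphi_k(z):=A_k\rho_k^2\,\varphi\Big(\frac{z-z_k}{\rho_k}\Big),
\]
where the measure $p$ is rescaled as a density. For each fixed $j$ and all large $k$,
\[
\|\Delta p_k+\p_s^2\p_t^2\varphi_k\|_{C^j}\le k\rho_k^{-j-2}M_k^{j+4-\sqrt{D_k}}\le k^{2j+5}2^{-\sqrt k}.
\]
Also $\varphi_k\le k2^{-\sqrt k}$, and the marginals of $p_k$ are bounded by $kA_k$. Hence the sums $P:=\sum_{k\ge k_0}p_k$ and $\Phi:=\sum_{k\ge k_0}\varphi_k$ have the following properties: $\Phi$, $\U P$, and $\V P$ are continuous, $\Phi=0$ on $\spt P$, and
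\[
\Psi:=\Delta P+\p_s^2\p_t^2\Phi\in C_c^\infty(\R^2).
\]

\medskip\noindent
$\bullet$ \textit{Step 2: Definition of the cost.}
Let $P_1,P_2$ be the densities of the marginals of $P$. Integrating the definition of $\Psi$ in $t$ against $1$ and $t$, we get
\[
P_1''(s)=\int\Psi(s,t)\,dt,\qquad\frac{d^2}{ds^2}\int t\,P_s(dt)=\int t\,\Psi(s,t)\,dt.
\]
So the mass and the first moment of $P_s$ are smooth functions of $s$, and similarly for $P^t$. Since $|\tau|/2=\tau_+-\tau/2$, it follows that $\U P+\V P+\Phi$ differs by a smooth function from
\[
\int(t-t')_+P_s(dt')+\int(s-s')_+P^t(ds')+\Phi=(s_+t_+)*\Psi .
\]
Therefore $\U P+\V P+\Phi$ is smooth.

We now make the marginals constant. Fix $a\in C_c^\infty(-3,3)$ with $|a|\le1$, $a=1$ on $[-1,1]$, and $\int a=0$, and fix a probability density $b\in C^\infty_c(3,4)$. On $Q_4$ we define
\[
\bar p:=1-a\otimes a+P-P_1\otimes b-b\otimes P_2+P(\R^2)\,b\otimes b .
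\]
If $k_0$ is large, then $P_1,P_2\le1/\|b\|_\infty$, so $\bar p\ge0$. Both marginals of $\bar p$ have density $8$. Moreover $\bar p=P$ on $Q_1$, and $\bar p-P$ is smooth. Hence
\[
W:=\U\bar p+\V\bar p+\Phi
\]
is smooth on $Q_4$, and we extend it to an element of $C_c^\infty(\R^2)$. Lemma \ref{lem:converse}, applied to $(\bar p,\Phi)$, describes the optimal plan $\gamma$ for $c_W$.

Since $\bar p=1$ near $\p Q_4$, for $(s,t)$ near $\p Q_4$ we have $\xi=t$ and $\eta=s$. Thus $T$ is the identity outside some square $Q_{L}$ with $L<4$, and it maps $Q_L$ into itself. Theorem \ref{thm:upper} with $K=Q_L$ gives $|\NN_r(\Sigma)|\le Cr^{2/3}$.

\medskip\noindent
$\bullet$ \textit{Step 3: The lower bound.}
Set $r_k:=kA_k\rho_k/N_k=2^{-(3+o(1))k}$. By Theorem \ref{thm:block}(iii) there is a set $\G_k\subset z_k+\rho_kQ_1$ with
\[
\bar p(\G_k)\ge A_k\rho_k^2/k=2^{-(2+o(1))k}
\]
such that each $(s,t)\in\G_k$ admits a point $t'$ with $\Phi(s,t')>0$ and $\bar p_s([t,t'])\le r_k$. Let $\xi':=\p_t\,\U\bar p(s,t')$. By Lemma \ref{lem:converse} we have $(s,\xi')\in J$, and every $\xi$ that $\gamma$ associates with $(s,t)$ satisfies $|\xi-\xi'|\le r_k$. Since $(s,\xi)$ is distributed according to the Lebesgue measure,
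\[
|\NN_r(J)|\ge2^{-(2+o(1))k}\qquad\text{whenever }r>r_k.
\]
Taking the smallest $k$ with $r_k<r$, we conclude that $|\NN_r(J)|\ge r^{2/3+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By compactness there are a compact neighborhood $K'\subset X$ of $K$ and a compact set $K''\subset Y$ such that $T(x)\in K''$ for a.e.\ $x\in K'$. Let $\Gamma_\kappa$ be the set of pairs $(x_0,y_0)\in K'\times K''$ such that
\begin{equation}\label{eq:kappa}
\D(x,y_0)\le\kappa|x-x_0|^2\quad\forall\,x\in\overline X,\qquad\D(x_0,y)\le\kappa|y-y_0|^2\quad\forall\,y\in\overline Y.
\end{equation}
We claim that, for $\kappa$ large,
\begin{equation}\label{eq:weak}
\big|\{x\in K':(x,T(x))\notin\Gamma_\kappa\}\big|\le C/\kappa .
\end{equation}
Indeed, if $w$ is convex and $\ell$ is its tangent plane at a differentiability point $x_0$, then $w-\ell$ is nonnegative and subharmonic, so
\[
\sup_{B_\rho(x_0)}(w-\ell)\le C\int_0^{2\rho}\frac{\Delta w(B_\tau(x_0))}{\tau^{n-1}}\,d\tau\le C\rho^2\sup_{\tau\le2\rho}\frac{\Delta w(B_\tau(x_0))}{\tau^n}.
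\]
We apply this to $u+C|x|^2$ near $K'$ and to $v+C|y|^2$ near $K''$. The weak $(1,1)$ inequality for the maximal function then gives \eqref{eq:kappa} in balls of a fixed radius, outside a set of pairs of $\gamma$-measure at most $C/\kappa$. Outside these balls \eqref{eq:kappa} holds for $\kappa$ large because $\D$ is bounded. Since $f$ is bounded below on $K'$, \eqref{eq:weak} follows.

By Theorem \ref{thm:radius}, if $(x,T(x))\in\Gamma_\kappa$ then $\dist(x,\Sigma)\ge c_0\kappa^{-3/2}$. For $r$ small we choose $\kappa$ so that $r=c_0\kappa^{-3/2}$, and \eqref{eq:weak} yields $|\NN_r(\Sigma\cap K)|\le Cr^{2/3}$.
\end{proof}

\section{Frequency multiplication}\label{sect:block}

Here we construct the blocks used above. We write $[t,t']$ for the closed interval with endpoints $t$ and $t'$, in either order.

\begin{theorem}\label{thm:block}
Let $D\ge2$ be an even integer. There exist constants $M_0$, $C$, and $C_j$ $(j\ge0)$, depending on $D$, such that the following holds. Let $M\ge M_0$ be an integer and $N:=M^{D+1}$. Then there are a measure $p\ge0$ and a continuous function $\varphi\ge0$, compactly supported in the interior of $Q_1$, such that:
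\begin{enumerate}
\item[(i)] $\varphi=0$ on $\spt p$, $\varphi\le CN^2$, the marginals of $p$ have densities at most $C$, and $\U p,\V p\in C(\R^2)$;
\item[(ii)] $\Delta p+\p_s^2\p_t^2\varphi$ is smooth, with $C^j$ norm at most $C_jN^2M^{j+4}$ for every $j$;
\item[(iii)] $p(\G)\ge1/C$, where
\[
\G:=\big\{(s,t):\ \text{there is $t'$ with $\varphi(s,t')>0$ and $p_s([t,t'])\le C/N$}\big\}.
\]
\end{enumerate}
\end{theorem}

The point is that each derivative in (ii) costs a factor $M$, while the tears in (iii) have frequency $N$.

It is useful to think of $U(s,\cdot)$ and $V(\cdot,t)$ as two crossing families of elastic strings, subject to the constraint $U+V\le W$, with $p$ as the contact force. If a string is held at $\pm1$ and receives a force $F$ very close to the origin, its displacement near the origin is about $-F/2$. We design $W$ so that a group of columns and a group of rows touch only along curves of the form $s\equiv Mt$. There the constraint says that the two displacements have constant sum, so an oscillation along the columns forces an oscillation $M$ times faster along the rows. These rows touch a new group of columns in the same way, and so on. The last rows meet a rectangle where $W$ is constant, which they alternately touch and leave $N$ times. We write down this configuration approximately, and then use an energy estimate to show that the true optimal plan behaves in the same way.

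\begin{proof}
We work in a large square $Q_R$, with a small parameter $\mu$ and with $\lambda:=\sqrt\mu$. The value of $R$, specified in Step 5, depends only on $D$. We then take $\mu$ small depending on $D$ and $R$, and finally $M_0$ such that $M_0^{-2}\le\lambda$. In Steps 1--5, $C_*$ denotes constants depending only on $D$, while $C$ and $O(\cdot)$ may also depend on $R$. None of them depends on $\mu$ or $M$.

\medskip\noindent
$\bullet$ \textit{Step 1: The chain of contacts.}
Fix smooth nonnegative $1$-periodic functions $m$ and $\psi$ such that
\[
m\psi\equiv0,\qquad\int_0^1m=1,\qquad\psi=1\ \text{ on }[0,1/4].
\]
Set $m_D:=m$ and, for $j=D,D-1,\dots,0$,
\[
F_j:=b_j+(-1)^j\psi,\qquad m_{j-1}:=F_j-m_j,
\]
where the constant $b_j$ is chosen so large that $m_{j-1}\ge0$. We also define the constant functions $F_{-1}:=\int_0^1m_{-1}$ and $F_{D+1}:=1$.

For $-1\le j\le D+1$ let
\[
I_j:=[(2j+2)\mu,(2j+3)\mu],\qquad\theta_j(\tau):=M^{j+1}\tau/\mu .
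\]
We regard $I_j$ as a group of columns if $j$ is odd, and as a group of rows if $j$ is even. For $-1\le j\le D$, let $\Pi_j$ be the square where the groups $I_j$ and $I_{j+1}$ cross. On and near $\Pi_j$ we denote by $\tau$ the coordinate corresponding to $I_j$ and by $\tau'$ the one corresponding to $I_{j+1}$. Thus $(s,t)=(\tau,\tau')$ for $j$ odd, and $(s,t)=(\tau',\tau)$ for $j$ even. In particular $\Pi_D=\{s\in I_{D+1},\ t\in I_D\}$.

We define a measure $\nu_j$ on each $\Pi_j$. At the two ends of the chain we set
\[
\nu_{-1}:=\mu^{-1}m_{-1}(\theta_0(\tau'))\,d\tau\,d\tau',\qquad\nu_D:=\mu^{-1}m_D(\theta_D(\tau))\,d\tau\,d\tau'.
\]
For $0\le j\le D-1$, $\nu_j$ is the lift of the measure $m_j(\theta_{j+1}(\tau'))\,d\tau'$ on $I_{j+1}$ to the graph
\begin{equation}\label{eq:link}
\{(\tau,\tau')\in I_j\times I_{j+1}:\ \tau\equiv M\tau'\ \ \mathrm{mod}\ \mu\}.
\end{equation}
On this graph $\theta_j(\tau)\equiv\theta_{j+1}(\tau')$ mod $1$, and the $M$-to-one map $\tau'\mapsto\tau$ preserves the Lebesgue measure. Hence the marginal of $\nu_j$ on $I_j$ has density $m_j(\theta_j)$. Since $m_{j-1}+m_j=F_j$, the marginals of $\nu:=\sum_j\nu_j$ have densities
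\[
F(s):=\sum_{j\text{ odd}}F_j(\theta_j(s))\1_{I_j}(s),\qquad G(t):=\sum_{j\text{ even}}F_j(\theta_j(t))\1_{I_j}(t).
\]
The total mass $|\nu|\le C_*\mu$ does not depend on $M$.

Let $Z:=[-(2D+6)\mu,(2D+6)\mu]$, and let $Z'\subset Z$ be the set of points outside $\bigcup_jI_j$ at distance at most $\mu^2$ from this union. Choose smooth cutoffs $0\le\chi_j\le1$, independent of $M$, equal to $1$ on $\Pi_j$ and supported in its $\mu^2$-neighborhood. We set $W_1:=\sum_{j=-1}^D\chi_jH_j$, where
\[
\begin{split}
H_{-1}&:=-\tfrac12\big(F_{-1}+F_0(\theta_0(\tau'))\big),\\
H_j&:=-\tfrac12(b_j+b_{j+1})+N^2\sin^2\big(\pi(\tau-M\tau')/\mu\big)\qquad(0\le j\le D-1),\\
H_D&:=-\tfrac12(b_D+1).
\end{split}
\]
Notice that $W_1\ge-C_*$, and that $W_1$ oscillates only at frequency $M/\mu$. Finally, we define
\[
\Lambda(\tau):=\tfrac12(1-|\tau|)_+,\qquad\varphi_1(s,t):=W_1(s,t)+F(s)\Lambda(t)+G(t)\Lambda(s).
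\]
We claim that
\begin{equation}\label{eq:phi1}
\varphi_1\ge-C\lambda\1_Z(s)-C\1_{Z'}(s)-C\1_{Z'}(t)\ \text{ everywhere},\qquad|\varphi_1|\le C\mu\quad\nu\text{-a.e.}
\end{equation}
Indeed, $\Lambda=1/2+O(\mu)$ on $Z$. Hence $\varphi_1=O(\mu)$ on $\Pi_{-1}$, and
\begin{equation}\label{eq:target}
\varphi_1(s,t)=\tfrac12\psi(\theta_D(t))+O(\mu)\qquad\text{on }\Pi_D,
\end{equation}
where the first term vanishes $\nu_D$-a.e.\ because $m\psi=0$. On the other squares, writing $\sigma:=|\sin(\pi(\tau-M\tau')/\mu)|$, we have
\[
\varphi_1=N^2\sigma^2+\tfrac12(-1)^j\big(\psi(\theta_j(\tau))-\psi(\theta_{j+1}(\tau'))\big)+O(\mu).
\]
This is $O(\mu)$ on the graph \eqref{eq:link}. In general $\theta_j(\tau)-\theta_{j+1}(\tau')$ is within $M^D\sigma$ of an integer, so
\[
\varphi_1\ge N^2\sigma^2-CM^D\sigma-C\mu\ge-C(M^{-2}+\mu)\ge-C\lambda.
\]
Outside the squares, either $W_1=0$ or one of the coordinates lies in $Z'$. This proves \eqref{eq:phi1}.

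\medskip\noindent
$\bullet$ \textit{Step 2: The cost and an approximate solution.}
Let $0\le\beta\le1$ be smooth, even, equal to $1$ on $[-1,1]$, and supported in $(-2,2)$. Let $\omega\le1/\lambda$ be a smooth even probability density supported in $\{1\le|\tau|\le1+\lambda\}$. With $\bar F:=\max_j\|F_j\|_\infty\ge1$, we define on $Q_R$
\[
p_0:=1-\beta\otimes\beta+\bar F(\beta\otimes\omega+\omega\otimes\beta),\qquad\tilde p:=p_0+\nu-F\otimes\omega-\omega\otimes G.
\]
The last two terms are the reactions that hold the strings at $\pm1$. We have $0\le\tilde p\le p_0+\nu$ and $p_0=0$ on $Q_1$, while
\[
\tilde p=p_0=1\qquad\text{on }\Omega:=Q_R\setminus(-2,2)^2.
\]
Both marginals of $\tilde p$ have the smooth density $q(\tau):=\int_{-R}^R p_0(\tau,t)\,dt-|\nu|\omega(\tau)$, which satisfies $1\le q\le C(1+\omega)$. In particular $q\le C$ on $[-1,1]$.

The functions $U_0:=\U p_0$ and $V_0:=\V p_0$ are smooth on $Q_R$. They are constant on $Q_1$: for instance, if $|s|\le1$ then $p_0(s,\cdot)$ is even, vanishes on $[-1,1]$, and does not depend on $s$. Let $e$ be a smooth function with $e(\tau)=|\tau|/2$ for $|\tau|\ge\mu$ and $|e(\tau)-|\tau|/2|\le\mu$ everywhere. We set
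\[
U_*:=U_0-|\nu|\,\omega\otimes e,\qquad V_*:=V_0-|\nu|\,e\otimes\omega,\qquad W:=U_*+V_*+W_1 .
\]
Then $|U_*-U_0|+|V_*-V_0|\le C\lambda$, the functions $U_*$ and $V_*$ are constant on $Q_1$, and
\begin{equation}\label{eq:W}
W\text{ is constant on }\Pi_D,\qquad\p_s^2\p_t^2W=\Delta p_0=0\ \text{ on }\Omega .
\end{equation}

Let $\tilde U:=\U\tilde p$, $\tilde V:=\V\tilde p$, and $\tilde\varphi:=W-\tilde U-\tilde V$. Since $\nu$ is supported in $Z\times Z$,
\[
\begin{gathered}
\U\nu=F(s)\big(\tfrac12|t|+O(\mu)\big),\qquad\U(F\otimes\omega)=F(s)\big(\tfrac12\max\{|t|,1\}+O(\lambda)\big),\\
\U(\omega\otimes G)=|\nu|\,\omega(s)\big(e(t)+O(\mu)\big).
\end{gathered}
\]
Hence, setting $E:=\lambda\1_Z+\mu^2\omega+\1_{Z'}$ and arguing in the same way for $\tilde V$,
\begin{equation}\label{eq:tilde}
|\tilde U-U_*+F(s)\Lambda(t)|\le CE(s),\qquad|\tilde V-V_*+G(t)\Lambda(s)|\le CE(t).
\end{equation}
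In particular $|\tilde\varphi-\varphi_1|\le C(E(s)+E(t))$. Since $\varphi_1=0$ on $\spt p_0$, \eqref{eq:phi1} gives
\begin{equation}\label{eq:almost}
\tilde\varphi\ge-C\big(E(s)+E(t)\big)\ \text{ on }Q_R,\qquad|\tilde\varphi|\le C\big(E(s)+E(t)\big)\quad\tilde p\text{-a.e.}
\end{equation}
The total error is much smaller than the width $\mu$ of a group of strings:
\begin{equation}\label{eq:E}
\int_{-R}^R Eq\le C\big(\lambda\mu+\mu^2/\lambda+\mu^2\big)\le C\mu^{3/2}.
\end{equation}

\medskip\noindent
$\bullet$ \textit{Step 3: Most strings are close to the approximate ones.}
Let $\gamma,p,U,V,\varphi$ be given by Lemma \ref{lem:direct} for these $W$ and $q$, and set $\hat U:=U-\tilde U$, $\hat V:=V-\tilde V$. For a.e.\ $s$ the measure $p_s-\tilde p_s$ has total mass zero, so by Lemma \ref{lem:direct}(b) and an integration by parts
\[
\int_{-R}^R\hat U_t(s,t)^2\,dt=-\int\hat U(s,\cdot)\,d(p_s-\tilde p_s).
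\]
We integrate in $s$ and add the corresponding identity for $\hat V$. Since $\hat U+\hat V=\tilde\varphi-\varphi$ and $\int\varphi\,dp=0$, we obtain
\begin{equation}\label{eq:energy}
\iint_{Q_R}\big(\hat U_t^2+\hat V_s^2\big)+\int\varphi\,d\tilde p=\int\tilde\varphi\,d\tilde p-\int\tilde\varphi\,dp\le C\mu^{3/2}.
\end{equation}
The inequality follows from \eqref{eq:almost} and \eqref{eq:E}, because all the marginals of $p$ and $\tilde p$ have density $q$.

Let $o_1(s)$ and $o_2(t)$ be the oscillations of $\hat U(s,\cdot)$ and $\hat V(\cdot,t)$ on $[-R,R]$. Since $\tilde p=1$ on $\Omega$, \eqref{eq:almost}--\eqref{eq:energy} give
\[
\int o_1^2+\int o_2^2+\iint_\Omega|\hat U+\hat V|\le C\mu^{3/2}.
\]
Pick $t_0\in[2,3]$ with $o_2(t_0)\le C\mu^{3/4}$ and $\int|\hat U+\hat V|(s,t_0)\,ds\le C\mu^{3/2}$. After adding opposite constants to $U$ and $V$, we have $|\hat V(\cdot,t_0)|\le C\mu^{3/4}$, and therefore
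\[
\sup_t|\hat U(s,t)|\le o_1(s)+|\hat U+\hat V|(s,t_0)+C\mu^{3/4}.
\]
So we can pick $s_0\in[2,3]$ with $|\hat U(s_0,\cdot)|\le C\mu^{3/4}$ and $\int|\hat U+\hat V|(s_0,t)\,dt\le C\mu^{3/2}$, and we get in the same way
\[
\sup_s|\hat V(s,t)|\le o_2(t)+|\hat U+\hat V|(s_0,t)+C\mu^{3/4}.
\]
We say that a column $s$ is \emph{good} if $s\notin Z'$ and $|\hat U(s,\cdot)|\le\mu^{1/8}$, and that a row $t$ is good if $t\notin Z'$ and $|\hat V(\cdot,t)|\le\mu^{1/8}$. Null sets of exceptional slices are declared bad. By Chebyshev's inequality,
\begin{equation}\label{eq:bad}
|\{\text{bad columns}\}|+|\{\text{bad rows}\}|\le C\mu^{5/4}.
\end{equation}
By \eqref{eq:tilde}, for $\mu$ small,
\begin{equation}\label{eq:good}
\begin{split}
|U-U_*+F(s)\Lambda(t)|&\le2\mu^{1/8}\quad\text{on good columns},\\
|V-V_*+G(t)\Lambda(s)|&\le2\mu^{1/8}\quad\text{on good rows}.
\end{split}
\end{equation}
In particular $|\varphi-\varphi_1|\le4\mu^{1/8}$ wherever a good column meets a good row.

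\medskip\noindent
$\bullet$ \textit{Step 4: There are many tears in $\Pi_D$.}
Let $s\in I_{D+1}$ be good. Then $F(s)=1$, so by \eqref{eq:good} the convex function $U(s,t)$ equals a constant plus $|t|/2+O(\mu^{1/8})$ for $|t|\le1$. Hence
\[
p_s([-1/2,1/2])\ge1/2.
\]
If $t\in[-1/2,1/2]\setminus I_D$ is good, then $W_1(s,t)=0$ and $\varphi_1(s,t)\ge1/4$. Thus $\varphi(s,t)>0$, and such points carry no mass.

Divide $I_D$ into $N$ intervals of length $\delta:=\mu/N$. On the first quarter of each of them $\psi(\theta_D)=1$. We call such an interval good if its first quarter contains a good row $t'$. In this case \eqref{eq:target} shows that $\varphi(s,t')>0$ for every good $s\in I_{D+1}$. By \eqref{eq:bad}, the remaining intervals have total length at most $C\mu^{5/4}$. Let $\G_0$ be the set of points $(s,t)\in\Pi_D$ such that $s$ is good and $t$ lies in a good interval. Since $q\le C$ on $[-1,1]$, we have shown that
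\begin{equation}\label{eq:G0}
p(\G_0)\ge\mu/2-C\mu^{5/4}\ge\mu/3,
\end{equation}
and that each $(s,t)\in\G_0$ admits $t'$ with $|t-t'|\le\delta$ and $\varphi(s,t')>0$.

It remains to prove that the measures $p_s$ do not concentrate on few intervals. Define
\[
\bar v(\eta,t):=\max_{s\in I_{D+1}}\{s\eta+U(s,t)\}.
\]
This function is convex in $t$, with Lipschitz constant at most $C$. Consider a point of $\spt\gamma$ with $(s,t)\in\Pi_D$. Since $W$ is constant on $\Pi_D$, Lemma \ref{lem:direct} gives, for all $s'\in I_{D+1}$,
\[
U(s',t)\le W-V(s',t)\le W-V(s,t)-\eta(s'-s)=U(s,t)-\eta(s'-s).
\]
So the maximum defining $\bar v(\eta,t)$ is attained at $s$. It follows that, $\gamma$-a.e.\ over $\Pi_D$,
\[
\begin{split}
\delta\,p_s([t-\delta,t+\delta])&\le U(s,t+2\delta)+U(s,t-2\delta)-2U(s,t)\\
&\le\bar v(\eta,t+2\delta)+\bar v(\eta,t-2\delta)-2\bar v(\eta,t).
\end{split}
\]
For each $\eta$ the last expression is nonnegative, and its integral over $t\in I_D$ is at most $C\delta^2$. Under $\gamma$ the pair $(\eta,t)$ is distributed according to the Lebesgue measure, and $|\eta|\le C$ when $t\in I_D$. Hence
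\[
\int_{\Pi_D}p_s([t-\delta,t+\delta])\,dp(s,t)\le C\delta=C\mu/N.
\]
By \eqref{eq:G0} and Chebyshev's inequality we conclude that, for a larger constant $C$,
\begin{equation}\label{eq:tears}
p\big(\{(s,t)\in\G_0:\ p_s([t-\delta,t+\delta])\le C/N\}\big)\ge\mu/4.
\end{equation}

\medskip\noindent
$\bullet$ \textit{Step 5: There are no tears in a surrounding frame.}
We first show that, on \emph{all} rows and columns,
\begin{equation}\label{eq:sup}
|U-U_0|+|V-V_0|\le C_*\qquad\text{on }Q_R.
\end{equation}
If $t\notin Z$ is good, then $G(t)=0$ and $W_1(\cdot,t)=0$, so \eqref{eq:good} gives $U\le W-V\le U_*+2\mu^{1/8}$ on the whole row. Such rows are $C\mu$-dense, and $U$ and $U_0$ are $(C/\lambda)$-Lipschitz in $t$. Since $\mu/\lambda=\lambda$, for $\mu$ small we get $U\le U_0+1$ on $Q_R$. Similarly $V\le V_0+1$.

Consequently, at every zero of $\varphi$ we have $U=W-V\ge U_0-C_*$. For a.e.\ $s$ this inequality holds on $\spt p_s$. It extends to the convex hull of $\spt p_s$, because $U(s,\cdot)$ is affine on the gaps and $U_0(s,\cdot)$ is convex. Beyond the convex hull $U(s,\cdot)$ grows with slope $q(s)/2$, while $|\p_tU_0|\le q(s)/2+C\lambda$. Hence $U\ge U_0-C_*-1$ on $Q_R$ for $\mu$ small. The same argument applies to $V$, proving \eqref{eq:sup}.

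On $\Omega$ we have $\p_t^2U_0=\p_s^2V_0=1$. So \eqref{eq:sup} bounds the length of the vertical segments in $\Omega$ on which $U$ is affine, and of the horizontal ones on which $V$ is affine. Thus there is $l\ge1$, depending only on $D$, such that every horizontal or vertical segment of length $l$ in $\Omega$ contains a zero of $\varphi$. We take $R:=2+10l$, and we claim that
\begin{equation}\label{eq:frame}
\varphi=0\qquad\text{on }\mathcal A:=\{2+3l<\max(|s|,|t|)<2+7l\}.
\end{equation}

Fix $(\bar s,\bar t)\in\mathcal A$. The square of side $4l$ centered at this point lies in $\Omega$. By \eqref{eq:W}, on this square $W=W'+W''$, with $W'$ affine in $t$ and $W''$ affine in $s$. Set $U':=U-W'$ and $V':=V-W''$, so that $\varphi=-U'-V'$. Given $t$ with $|t-\bar t|\le l$, let $s_1\le\bar s\le s_2$ be the zeros of $\varphi(\cdot,t)$ nearest to $\bar s$ on each side, and write $\bar s=\alpha s_1+(1-\alpha)s_2$ with $\alpha\in[0,1]$. Since $V'$ is convex in $s$ and $V'\le-U'$,
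\[
V'(\bar s,\tau)\le-\alpha U'(s_1,\tau)-(1-\alpha)U'(s_2,\tau)\qquad\text{for }|\tau-\bar t|\le l.
\]
Equality holds at $\tau=t$, because $V'(\cdot,t)$ is affine on $[s_1,s_2]$. So $V'(\bar s,\cdot)$ is an infimum of concave functions on $[\bar t-l,\bar t+l]$, and hence it is concave there. Suppose that $\varphi(\bar s,\bar t)>0$. Between the two zeros of $\varphi(\bar s,\cdot)$ nearest to $\bar t$ the function $U'(\bar s,\cdot)$ is affine, so $\varphi(\bar s,\cdot)$ is convex. Since it vanishes at both ends, this is a contradiction, and \eqref{eq:frame} follows.

\medskip\noindent
$\bullet$ \textit{Step 6: Conclusion.}
We now fix $\mu$, so that all constants depend only on $D$. By \eqref{eq:main}, \eqref{eq:W}, and \eqref{eq:frame}, $p$ is harmonic in $\mathcal A$. Since its mass is bounded independently of $M$, so are its derivatives on compact subsets of $\mathcal A$. Let $0\le\zeta\le1$ be a smooth cutoff, equal to $1$ on $Q_{2+4l}$ and supported in $Q_{2+6l}$. By \eqref{eq:main} and \eqref{eq:frame},
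\[
\Delta(\zeta p)+\p_s^2\p_t^2(\zeta\varphi)=\zeta\,\p_s^2\p_t^2W+2\nabla\zeta\cdot\nabla p+p\,\Delta\zeta .
\]
The functions $U_*$ and $V_*$ do not depend on $M$, and $\|W_1\|_{C^{j+4}}\le C_jN^2M^{j+4}$. Hence the pair $(\zeta p,\zeta\varphi)$ satisfies (ii). Property (iii) follows from \eqref{eq:tears}.

Concerning (i), the marginals of $\zeta p$ are at most $q$, and $\varphi\le CN^2$ by \eqref{eq:sup}. The continuity of $\U(\zeta p)$ follows from that of $U$ and from the identity
\[
\zeta p=(\zeta U)_{tt}-2(\zeta_tU)_t+\zeta_{tt}U,
\]
and similarly for $\V(\zeta p)$. Finally, we rescale $Q_R$ to $Q_1$ by passing to $(\zeta p)(Rz)$ and $R^{-2}(\zeta\varphi)(Rz)$, which only changes the constants.
\end{proof}

\section{Quadratic bounds and the radius of regularity}\label{sect:radius}

We return to the setting of Theorem \ref{thm:upper}, in any dimension, and prove the estimate used in its proof.

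\begin{theorem}\label{thm:radius}
Let $K'\subset X$ and $K''\subset Y$ be compact. There exists $c_0>0$ such that, if $\kappa\ge1/c_0$ and $(x_0,y_0)\in K'\times K''$ satisfies \eqref{eq:kappa}, then $u$ is smooth in $B_{c_0\kappa^{-3/2}}(x_0)$.
\end{theorem}

The exponent arises as follows. In suitable coordinates the cost is $-x\cdot y+O(|x|^2|y|^2)$, and the sections of height $h$ of both potentials lie between balls of radii about $\sqrt{h/\kappa}$ and $\sqrt{\kappa h}$. On them the error in the cost is of order $\kappa^2h^2$, which is negligible compared to $h$ when $h\ll\kappa^{-2}$. At such heights the regularity theory for the quadratic cost applies, and it gives smoothness in a ball of radius about $\sqrt{h/\kappa}$.

\begin{proof}
Assume that the statement is false. Then there are $\kappa_k\to\infty$, $\e_k\to0$, and pairs $(x_k,y_k)\in K'\times K''$ satisfying \eqref{eq:kappa} with $\kappa=\kappa_k$, such that $u$ is not smooth in the ball of radius $\e_k\kappa_k^{-3/2}$ around $x_k$. We write $\kappa=\kappa_k$ and $h:=\e_k\kappa^{-2}$, and we pass to subsequences without further mention. All constants are independent of $k$.

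\medskip\noindent
$\bullet$ \textit{Step 1: Normalization.}
We use the coordinates
\[
\tilde x:=D_yc(x_k,y_k)-D_yc(x,y_k),\qquad\tilde y:=[D_{xy}c(x_k,y_k)]^{-1}\big(D_xc(x_k,y)-D_xc(x_k,y_k)\big).
\]
By {\bf (C0)}-{\bf (C3)} these changes of variables are uniformly smooth and uniformly bi-Lipschitz on $\overline X$ and $\overline Y$. We replace $u$, $v$, and $c$ by
\[
\D(x,y_k),\qquad\D(x_k,y),\qquad c(x,y)-c(x,y_k)-c(x_k,y)+c(x_k,y_k),
\]
which does not change $\D$, and we drop the tildes. Now $c+x\cdot y$ vanishes, together with its gradient, on $\{x=0\}$ and on $\{y=0\}$. Hence
\begin{equation}\label{eq:quartic}
|c(x,y)+x\cdot y|\le C|x|^2|y|^2\qquad\text{on }\overline X\times\overline Y,
\end{equation}
and near the origin $c+x\cdot y$ is a combination of the monomials $x_ix_jy_{i'}y_{j'}$ with uniformly smooth coefficients. By \eqref{eq:kappa} we have $u\le C\kappa|x|^2$ and $v\le C\kappa|y|^2$. Using $\D(x,y)\ge0$ with $y=x/(C'\kappa)$ and $C'$ large, and then the symmetric choice, we also obtain
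\begin{equation}\label{eq:lower}
u(x)\ge\frac{|x|^2}{C\kappa}\quad\text{on }\overline X,\qquad v(y)\ge\frac{|y|^2}{C\kappa}\quad\text{on }\overline Y.
\end{equation}

Consider the convex function $w(x):=\max_{y\in\overline Y}\{x\cdot y-v(y)\}$ on $\R^n$. The bounds on $v$ give $|x|^2/(C\kappa)\le w(x)\le C\kappa|x|^2$ in $B_1$. So $\{w\le h\}$ lies between the balls of radii $\sqrt{h/\kappa}/C$ and $C\sqrt{\kappa h}$. By John's lemma there is a positive symmetric matrix $A$ such that $A^{-1}\{w\le h\}$ contains a unit ball and is contained in $B_{2n}$. It follows that
\begin{equation}\label{eq:A}
\|A\|+\|hA^{-1}\|\le C\sqrt{\kappa h}.
\end{equation}
We define
\[
u_k(x):=\frac{u(Ax)}h,\quad w_k(x):=\frac{w(Ax)}h,\quad v_k(y):=\frac{v(hA^{-1}y)}h,\quad c_k(x,y):=\frac{c(Ax,hA^{-1}y)}h.
\]
Then $w_k$ is the Legendre transform of $v_k$. By \eqref{eq:A}, the rescaled domains exhaust $\R^n$ and $c_k\to-x\cdot y$ in $C^\infty_{\rm loc}$. Moreover, by \eqref{eq:quartic}--\eqref{eq:A}, on the whole of the rescaled domains we have
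\begin{equation}\label{eq:error}
|c_k(x,y)+x\cdot y|\le\e\min\{|x|^2,u_k(x)\}\min\{|y|^2,v_k(y)\},\qquad\e:=C\e_k\to0.
\end{equation}

\medskip\noindent
$\bullet$ \textit{Step 2: Convergence of the potentials and of the contact points.}
We have $w_k(0)=0$ and $w_k\ge(|x|/(2n)-1)_+$, and $w_k\le1$ on some unit ball. Hence $w_k$ epi-converges to a lower semicontinuous convex function $w_\infty:\R^n\to[0,\infty]$ with the same properties. Let $\Omega$ and $\Omega^*$ be the interiors of the domains of $w_\infty$ and of its Legendre transform $w_\infty^*$. Both are nonempty. Also, $w_k\to w_\infty$ locally uniformly in $\Omega$, and $w_k^*\to w_\infty^*$ locally uniformly in $\Omega^*$ (see \cite[Theorems 7.6, 7.17, and 11.34]{RW}).

Since $u_k=\max_y(-c_k-v_k)$, by \eqref{eq:error} the value $u_k(x)$ lies between the two numbers
\[
(1\pm\e|x|^2)\,w_k\Big(\frac{x}{1\pm\e|x|^2}\Big)
\]
whenever $\e|x|^2<1$. Thus $u_k\to w_\infty$ locally uniformly in $\Omega$. Similarly, for any $x$ in the rescaled domain and $a:=\e u_k(x)$,
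\[
u_k(x)\ge(1+a)\,w_k\Big(\frac x{1+a}\Big)\ge x\cdot y'-(1+a)\,w_k^*(y')\qquad\forall\,y'\in\R^n.
\]
In other words, $x\cdot y'\le w_k^*(y')+(1+\e w_k^*(y'))u_k(x)$. We take $y'=(1+\alpha)y$, where $y$ ranges in a compact subset of $\Omega^*$ and $\alpha>0$ is small and fixed. For $k$ large we deduce that
\[
v_k(y)\le\max_x\big\{x\cdot y-(1-\e|y|^2)u_k(x)\big\}\le w_k^*((1+\alpha)y).
\]
Since also $v_k\ge w_k^*$, we conclude that $v_k\to w_\infty^*$ locally uniformly in $\Omega^*$.

Now let $x$ range in a compact subset of $\Omega$, and let $y$ be in contact with $x$. By \eqref{eq:error}, for $k$ large we have $v_k(y)\le2|x||y|$ and
\[
u_k(x')-u_k(x)\ge(x'-x)\cdot y-C\e\,v_k(y)\qquad\text{for }|x'-x|\le1.
\]
Choosing $x'-x$ in the direction of $y$, with small fixed length, we see that $y$ is bounded. Passing to the limit, every limit pair satisfies $y\in\p w_\infty(x)$. The symmetric statement holds when $y$ ranges in a compact subset of $\Omega^*$.

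\medskip\noindent
$\bullet$ \textit{Step 3: The limit is smooth near the origin.}
After multiplication by a common constant, the rescaled densities can be written as $\theta_kf_k$ and $g_k$, where $\theta_k>0$ and $f_k,g_k\to1$ in $C^\infty_{\rm loc}$. By Step 2, a ball compactly contained in $\Omega$ is transported into a bounded set, and a ball compactly contained in $\Omega^*$ receives its mass from a bounded set. Hence $\theta_k\to\theta\in(0,\infty)$.

Again by Step 2, the optimal maps converge to $\nabla w_\infty$ a.e.\ in $\Omega$, and their inverses converge to $\nabla w_\infty^*$ a.e.\ in $\Omega^*$. By Fatou's lemma,
\[
(\nabla w_\infty)_\sharp(\theta\1_\Omega)\le1,\qquad(\nabla w_\infty^*)_\sharp\1_{\Omega^*}\le\theta.
\]
Since the range of $\p w_\infty$ lies in $\overline{\Omega^*}$, the second inequality gives $|\p w_\infty(E)|\le\theta|E|$ for every compact set $E\subset\R^n$. The first gives the opposite inequality when $E\subset\Omega$. Thus $\det D^2w_\infty=\theta$ in $\Omega$ in the Alexandrov sense.

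We now repeat Alexandrov's argument. Let $S:=\{w_\infty\le1\}$, and let $x_1$ satisfy $w_\infty(x_1)\le1/2$. If $y\cdot(x-x_1)<1/2$ for all $x\in S$, then $w_\infty(x)-x\cdot y$ attains its minimum in $S$. So the convex set of such $y$ has measure at most $\theta|S|$. On the other hand, it contains a fixed ball around the origin, and it contains a point of norm $1/(4d)$ for every $d>\dist(x_1,\p S)$. Hence $\dist(x_1,\p S)$ is bounded below, and $\{w_\infty\le1/2\}$ is a compact subset of $\Omega$.

Therefore $w_\infty$ solves $\det D^2w_\infty=\theta$ in the bounded convex set $\{w_\infty<1/2\}$, with constant boundary values. Such a solution is strictly convex and smooth in the interior \cite{CY,Caf90}. In particular $w_\infty$ is smooth near $0$, $\nabla w_\infty(0)=0$, and $P:=D^2w_\infty(0)$ is positive definite with $\det P=\theta$.

\medskip\noindent
$\bullet$ \textit{Step 4: Conclusion.}
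We substitute $\rho P^{-1/2}x$ for $x$ and $\rho P^{1/2}y$ for $y$, and divide the potentials and the cost by $\rho^2$. We fix $\rho$ so small that, in the new variables, $w_\infty$ is smooth in $B_4$ and within $\min\{\delta_1/2,1/10\}$ of $|x|^2/2$ in $C^2(B_4)$. Since $\det P=\theta$, both densities now converge to $1$ after multiplication by a common constant.

Let $\mathcal C_1:=\overline B_1$, and let $\mathcal C_2$ be the set of points in contact with some point of $\mathcal C_1$. By Step 2 we have $B_{1/3}\subset\mathcal C_2\subset B_3$ for $k$ large. Since almost every $y$ is in contact with only one $x$, the optimal map sends the first density restricted to $\mathcal C_1$ onto the second one restricted to $\mathcal C_2$. Hence Theorem \ref{thm:DF} applies for $k$ large, and the rescaled potential is smooth in $B_{1/9}$.

By \eqref{eq:A}, this means that the original potential is smooth in a ball around $x_k$ of radius
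\[
\frac1C\sqrt{h/\kappa_k}=\frac1C\sqrt{\e_k}\,\kappa_k^{-3/2}.
\]
For $k$ large this radius exceeds $\e_k\kappa_k^{-3/2}$, a contradiction.
\end{proof}

\end{document}
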